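\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\bf On unique continuation for elliptic equations with a rough scalar conductivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Suppose $\gamma$ is a positive scalar function with modulus of continuity $\omega$ on a domain of $\R^d$, $d\ge3$. We show that the equation $\dv(\gamma\nabla v)=0$ has the unique continuation property for all such $\gamma$ if and only if $\int_0^1\omega(r)^{-2}dr=\infty$. In the H\"older scale, strong unique continuation holds for every exponent $\alpha\ge1/2$, and weak unique continuation fails for every $\alpha<1/2$. When the integral converges, uniqueness also fails in Calder\'on's problem for scalar conductivities with data on any proper closed part of the boundary. L\'evy's modulus $\sqrt{r\log(1/r)}$ makes the integral diverge. From this we obtain strong unique continuation and Courant's nodal theorem for the Anderson Hamiltonian with white noise potential in dimension three.
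\end{abstract}

\section{Introduction}

Let $U$ be a domain (a connected open set) of $\R^d$ and let $\gamma$ be a strictly positive continuous function on $U$. The form $\int_U\gamma\nabla v\cdot\nabla\phi\,dx$ gives rise to the conductivity equation
\begin{equation}\label{cond}
\dv(\gamma\nabla v)=0.
\end{equation}
More generally, for locally bounded vector fields $b,c$ and a locally bounded function $q$, put
\begin{equation}\label{L}
Lv:=\dv(\gamma\nabla v+cv)-b\cdot\nabla v-qv .
\end{equation}
All functions are real, and solutions are weak solutions in $H^1_{\rm loc}(U)$. An equation has the \emph{weak unique continuation property} if no nonzero solution vanishes on a nonempty open set. It has the \emph{strong} property if no nonzero solution vanishes to infinite order at a point $x_0$, that is, satisfies $\int_{B(x_0,r)}v^2dx=O(r^N)$ as $r\to0$ for every $N$. We ask how much continuity of $\gamma$ these properties require.

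For a matrix $A$ in place of $\gamma$, the question has a long history. Aronszajn, Krzywicki and Szarski proved the strong property for Lipschitz $A$ in \cite{AKS}; see also Garofalo and Lin \cite{GL} and Koch and Tataru \cite{KT}. In the plane no continuity is needed (cf.\ \cite{Al}). For $d\ge3$, Pli\'s \cite{Pl} gave a counterexample to the weak property with H\"older coefficients. Miller \cite{Mi} gave one in divergence form, and Mandache \cite{Man} gave one in divergence form whose coefficients are H\"older continuous of every order less than one.

These counterexamples rely on anisotropy and do not decide the scalar case. There, the work of Wolff \cite{Wo} gives the weak property for $\gamma\in W^{1,d}_{\rm loc}$. The best earlier result in the H\"older scale that we know of is due to Jeznach \cite{Je}, who proved the strong property for log-Lipschitz matrices and for scalar $\gamma\in C^\alpha$ with $\alpha>2/3$. This leaves open where the threshold for scalar conductivities lies.

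Two other questions depend on the answer. The first is Calder\'on's inverse problem. With data on the whole boundary, uniqueness was proved by Sylvester and Uhlmann \cite{SU} for smooth scalar conductivities and by Caro and Rogers \cite{CR} for Lipschitz ones. With data on a part of a sphere, it was proved by Isakov \cite{Is} for $C^2$ conductivities. Daud\'e, Kamran and Nicoleau \cite{DKN} deduced from Miller's example that uniqueness with partial data fails for H\"older \emph{matrices}. The second question concerns the Anderson Hamiltonian $-\Delta+\xi$, where $\xi$ is white noise. Moench \cite{Mo} proved unique continuation and Courant's theorem for it in dimension two by means of quasiconformal maps. In dimension three this tool is not available, and the associated conductivity just fails to be $C^{1/2}$.

Here we find the exact condition on the modulus of continuity of $\gamma$ and apply it to both questions. Our method comes from the treatment of generalized Feynman-Kac semigroups by Ma and Sun \cite{MS}, who combine an $h$-transform with a localization. For Brownian motion and bounded $u\in H^1$, their transform of the form $Q^u(f,g)=\mathcal E(f,g)+\mathcal E(u,fg)$ reads
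$$
Q^u(e^{-u}f,e^{-u}g)=\frac12\int e^{-2u}\big(\nabla f\cdot\nabla g-|\nabla u|^2fg\big)dx
$$
(cf.\ \cite[Theorem 2.3]{MS}). It exchanges a distributional potential for the scalar conductivity $e^{-2u}$, and the localization makes the remaining terms small in the form sense. We run this exchange backwards, and we localize to balls whose radius is the wavelength of a Carleman weight. The part of $\gamma$ visible at that scale becomes a potential, and the rest is a small perturbation of the form. Two more $h$-transforms lead to the counterexamples.

Several other ingredients are borrowed. For smooth $h$ the transform is the classical Liouville substitution, and smoothing $\gamma$ at a scale tied to a large parameter occurs in \cite{PPU}. Convex weights in the variable $-\log|x|$ are used in \cite{KT}, and weights defined from a modulus of continuity by a differential equation are used in \cite{DP}. Passing from one Fourier mode to the next across a sequence of layers is the scheme of \cite{Pl,Mi} and, for bounded potentials, of \cite{Me,FK}. The step from a failure of unique continuation to Calder\'on's problem follows \cite{DKN}.

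By a \emph{modulus} we mean a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$ and $\omega(r)>0$ for $r>0$. Then $\omega(r)/r$ is nonincreasing. Denote by $C^\omega_+(U)$ the set of strictly positive functions $\gamma$ on $U$ such that $|\gamma(x)-\gamma(y)|\le C\omega(|x-y|)$ on each compact subset, with $C$ depending on the subset. Our results are the following.

\begin{thm}\label{th1}
Let $d\ge3$ and let $\omega$ be a modulus. Statements (i) and (ii) below are equivalent.\\
(i) $\displaystyle\int_0^1\frac{dr}{\omega(r)^2}=\infty$.\\[1mm]
(ii) For every domain $U\subset\R^d$ and every $\gamma\in C^\omega_+(U)$, equation (\ref{cond}) has the weak unique continuation property.

Under (i), the weak property holds for every equation $Lv=0$ with $\gamma\in C^\omega_+(U)$. Suppose in addition that, for some $\beta\in(0,1]$ and $C_0\ge1$,
\begin{equation}\label{sc}
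\omega(\sigma r)\le C_0\,\sigma^\beta\omega(r),\qquad 0<\sigma,r\le1 .
\end{equation}
Then $Lv=0$ has the strong property, and the zero set of a nonzero solution has Lebesgue measure zero.
\end{thm}

In particular, the critical H\"older exponent is $1/2$, and it lies on the side of uniqueness.

For a bounded Lipschitz domain $U$ and a closed set $\Sigma\subset\partial U$, the local Dirichlet-to-Neumann form is
$$
\Lambda^\Sigma_\gamma(f,g):=\int_U\gamma\nabla w\cdot\nabla\phi\,dx,\qquad f,g\in H^{1/2}(\partial U)\ \text{supported in }\Sigma .
$$
Here $w\in H^1(U)$ solves (\ref{cond}) with trace $f$, and $\phi\in H^1(U)$ is any function with trace $g$.

\begin{thm}\label{th2}
Let $d\ge3$ and let $\omega$ be a modulus with $\int_0^1\omega(r)^{-2}dr<\infty$, for instance $\omega(r)=r^\alpha$ with $0<\alpha<1/2$. Let $U\subset\R^d$ be a bounded Lipschitz domain and let $\Sigma\ne\partial U$ be a closed subset of $\partial U$. Then there are infinitely many conductivities, of class $C^\omega_+$ near $\overline U$ and pairwise different on $U$, which have the same form $\Lambda^\Sigma_\gamma$.
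\end{thm}

Section 2 contains the proofs. Section 3 treats two examples: explicit moduli, and the three-dimensional Anderson Hamiltonian.

\section{Proof of the Main Results}

Multiplying $\omega$ by a constant, we may assume that $\omega(1)=1$. Then $r\le\omega(r)\le1$ on $[0,1]$. Write $B_r=B(0,r)$ and $B^*=B_1\setminus\{0\}$.

We first define the weights used in Subsections 2.1 and 2.2, where condition (i) is in force. Fix $\beta\in[0,1]$ and $C_0$ for which (\ref{sc}) holds. The choice $\beta=0$, $C_0=1$ is always possible. Let $K$ and $\tau_0$ be parameters with
\begin{equation}\label{par}
K\ge1,\qquad\tau_0\ge40,\qquad K\omega(1/\tau_0)\le1/40 .
\end{equation}
By (i), the relation
$$
\int_{1/\tau(t)}^{1/\tau_0}\frac{dr}{\omega(r)^2}=K^2\int_0^te^{-2\beta s}ds
$$
defines an increasing $C^1$ function $\tau:[0,\infty)\to[\tau_0,\infty)$. If $\beta>0$, the right side is bounded, and so $\tau$ is bounded. Condition (i) is used only for these two facts. Put
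$$
\varphi(t)=\int_0^t\tau(s)ds,\qquad \eps=Ke^{-\beta t}\omega(1/\tau),\qquad \nu=\eps\tau,\qquad\rho=e^{-t}/\tau .
$$
Differentiating the definition of $\tau$, and using (\ref{par}) and (\ref{sc}), we get
\begin{equation}\label{w1}
\tau'=\nu^2,\qquad\eps\le1/40,\qquad\rho\le\omega(\rho)\le C_0\eps/K .
\end{equation}
Since $e^{\beta t}\nu=K\tau\omega(1/\tau)$ and $\omega$ is concave,
\begin{equation}\label{w2}
e^{\beta t}\nu\ \text{ is locally Lipschitz, nondecreasing and at least }1.
\end{equation}
We regard all these functions also as radial functions on $B^*$, through $t=-\log|x|$. For $f\in H^1_{\rm loc}(B^*)$ we write
$$
[f]:=\big(|\nabla f|^2+\rho^{-2}f^2\big)^{1/2}.
$$

\subsection{The weighted estimate for $\Delta$ on $B^*$}

\begin{lem}\label{ode}
Let $\lambda\ge0$ and let $z\in H^1(0,\infty)$ have compact support in $(0,\infty)$. Let $a$ be either $\tau+\lambda$ or $\tau-\lambda$. Then
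$$
\int\eps z^2dt\le70^2\int\frac{(z'-az)^2}{\eps(\tau+\lambda)^2}dt .
$$
\end{lem}

\begin{proof}
Let $y\in H^1(0,\infty)$ have compact support in $(0,\infty)$, and put $I=\int|y|\,|y'-ay|\,dt$. The function $a$ is increasing. Integrate the identity $(y^2/2)'=ay^2+y(y'-ay)$ over $(t,\infty)$ if $a(t)\ge0$, and over $(0,t)$ if $a(t)\le0$. This gives
\begin{equation}\label{o1}
\sup y^2\le2I,\qquad\int|a|y^2dt\le I .
\end{equation}

Let $S=\{t:|a(t)|<\nu(t)\}$. We claim that
\begin{equation}\label{o2}
\int_S\nu\,dt\le8 .
\end{equation}
If $a=\tau+\lambda$, then $S$ is empty. Let $a=\tau-\lambda$ and let $t_1<t_2$ be points of $S$. At both points $|\tau-\lambda|<\tau/3$, so $\tau(t_2)\le2\tau(t_1)$. Put $A=e^{\beta t_1}\nu(t_1)$. By (\ref{w2}), and because $\omega(1/\tau)$ is nonincreasing in $t$, we have $A\le e^{\beta t}\nu\le2A$ on $[t_1,t_2]$. Since $a'=\nu^2$,
$$
A^2\int_{t_1}^{t_2}e^{-2\beta t}dt\le a(t_2)-a(t_1)\le\nu(t_1)+\nu(t_2)\le2A\big(e^{-\beta t_1}+e^{-\beta t_2}\big).
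$$
For every $\beta\ge0$ we have
$$
\int_{t_1}^{t_2}e^{-2\beta t}dt=\frac{e^{-\beta t_1}+e^{-\beta t_2}}2\int_{t_1}^{t_2}e^{-\beta t}dt .
$$
Hence $A\int_{t_1}^{t_2}e^{-\beta t}dt\le4$, and so $\int_{t_1}^{t_2}\nu\,dt\le8$. This proves (\ref{o2}).

For both choices of $a$, $\eps(\tau+\lambda)\le2\nu+|a|\le3|a|+2\nu1_S$. Thus (\ref{o1}) and (\ref{o2}) yield
\begin{equation}\label{o3}
\int\eps(\tau+\lambda)y^2dt\le35\,I .
\end{equation}
Now take $y=z/\sqrt{\tau+\lambda}$. Then
$$
|y|\,|y'-ay|\le\frac{|z|\,|z'-az|}{\tau+\lambda}+\frac{\nu^2z^2}{2(\tau+\lambda)^2}
\le\frac{|z|\,|z'-az|}{\tau+\lambda}+\frac{\eps z^2}{80}.
$$
Inserting this into (\ref{o3}) and absorbing the last term, we find
$$
\int\eps z^2dt\le70\int\frac{|z|\,|z'-az|}{\tau+\lambda}dt .
$$
The Cauchy-Schwarz inequality gives the assertion.
\end{proof}

\begin{lem}\label{lap}
Let $f\in H^1$, and let $F$ and $F_0$ be a vector field and a function in $L^2$. Assume that all three have compact support in $B^*$ and that $\Delta f=\dv F+F_0$. Then
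$$
\int\eps e^{2\varphi}[f]^2dx\le C\int\eps^{-1}e^{2\varphi}\big(|F|^2+\rho^2F_0^2\big)dx ,
$$
where $C$ is an absolute constant.
\end{lem}

\begin{proof}
Let $\kappa=(d-2)/2$ and $x=e^{-t}\theta$ with $|\theta|=1$, so that $dx=e^{-(2\kappa+2)t}dt\,d\theta$. Write
$$
f=e^{\kappa t}\tilde f,\qquad F=e^{(\kappa+1)t}(-P\theta+Q),\qquad F_0=e^{(\kappa+2)t}R,
$$
where $Q$ is tangent to the sphere. Then
$$
\nabla f=e^{(\kappa+1)t}\big(-(\partial_t\tilde f+\kappa\tilde f)\theta+\nabla_\theta\tilde f\big),
$$
and therefore
\begin{align}
[f]^2dx&=\big((\partial_t\tilde f+\kappa\tilde f)^2+|\nabla_\theta\tilde f|^2+\tau^2\tilde f^2\big)dt\,d\theta,\label{c1}\\
(|F|^2+\rho^2F_0^2)dx&=\big(P^2+|Q|^2+\tau^{-2}R^2\big)dt\,d\theta.\label{c2}
\end{align}

Let $(Y_j)$ be an orthonormal basis of spherical harmonics, with $-\Delta_\theta Y_j=\mu_jY_j$, and put $\lambda_j=(\mu_j+\kappa^2)^{1/2}$. Denote by $f_j,P_j,R_j$ the coefficients of $\tilde f,P,R$. Put $Q_j=\mu_j^{-1/2}\int Q\cdot\nabla_\theta Y_j\,d\theta$, with $Q_j=0$ if $\mu_j=0$. Bessel's inequality gives $\sum_jQ_j^2\le\int|Q|^2d\theta$.

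The equation says that $\int\big((\nabla f-F)\cdot\nabla\phi+F_0\phi\big)dx=0$ for all test functions $\phi$. Take $\phi=e^{\kappa t}\chi(t)Y_j(\theta)$ with $\chi\in C_0^\infty(0,\infty)$. The term $\kappa(f_j\chi)'$ integrates to zero, and we find that $p_j:=f_j'-P_j$ satisfies
$$
p_j'=\lambda_j^2f_j+g_j,\qquad g_j:=R_j-\kappa P_j-\sqrt{\mu_j}\,Q_j .
$$
Hence $z_\pm:=e^\varphi(p_j\pm\lambda_jf_j)$ are compactly supported $H^1$ functions with
$$
z_\pm'-(\tau\pm\lambda_j)z_\pm=e^\varphi(g_j\pm\lambda_jP_j).
$$
Moreover,
$$
|g_j\pm\lambda_jP_j|\le(\tau+\lambda_j)\big(2|P_j|+|Q_j|+|R_j|/\tau\big).
$$
Apply Lemma \ref{ode} to $z_+$ and $z_-$. Since $f_j'=p_j+P_j$ and $\eps\le\eps^{-1}$, we obtain
\begin{equation}\label{c3}
\int\eps e^{2\varphi}\big(f_j'^2+\lambda_j^2f_j^2\big)dt\le C\int\eps^{-1}e^{2\varphi}\big(P_j^2+Q_j^2+\tau^{-2}R_j^2\big)dt .
\end{equation}

By (\ref{w2}), $(\nu e^{2\varphi})'\ge(2\tau-\beta)\nu e^{2\varphi}\ge\eps\tau^2e^{2\varphi}$ a.e. An integration by parts gives
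$$
\int\eps\tau^2e^{2\varphi}f_j^2dt\le2\int\eps\tau e^{2\varphi}|f_jf_j'|dt,
$$
and so
\begin{equation}\label{c4}
\int\eps\tau^2e^{2\varphi}f_j^2dt\le4\int\eps e^{2\varphi}f_j'^2dt .
\end{equation}
Summing (\ref{c3}) and (\ref{c4}) over $j$ and using (\ref{c1}) and (\ref{c2}) proves the lemma.
\end{proof}

\subsection{The weighted estimate for $L$ on $B^*$}

We transfer Lemma \ref{lap} to $L$ by an $h$-transform localized at the scale $\rho$.

\begin{thm}\label{car}
Assume (i). Let $U\supset\overline{B_1}$, $\gamma\in C^\omega_+(U)$, and let $L$ be given by (\ref{L}). There are constants $K$ and $C$ such that, for every $\tau_0$ satisfying (\ref{par}),
\begin{equation}\label{carl}
\int\eps e^{2\varphi}[v]^2dx\le C\int\eps^{-1}e^{2\varphi}\big(|G|^2+\rho^2G_0^2\big)dx
\end{equation}
whenever $v\in H^1$ and $G,G_0\in L^2$ have compact support in $B^*$ and $Lv=\dv G+G_0$.
\end{thm}

\begin{proof}
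In this proof $C$ depends on $d$ and on the coefficients of $L$, but not on $K$ or $\tau_0$.

As a function of $r=|x|$, $\rho$ has derivative $1/\tau+\eps^2\in(0,1/20)$. So $\rho$ is $\frac1{20}$-Lipschitz on $B^*$. Choose a maximal family of points $x_i\in B^*$ such that the balls $B(x_i,\rho_i)$, $\rho_i:=\rho(x_i)$, are disjoint. By maximality, the balls $B(x_i,3\rho_i)$ cover $B^*$. On $B(x_i,4\rho_i)\cap B^*$ we have $4/5\le\rho/\rho_i\le6/5$. Comparing volumes, we see that the balls $B(x_i,4\rho_i)$ are locally finite in $B^*$ and that their overlap there is bounded in terms of $d$. Hence there is a smooth partition of unity $(\chi_i)$ on $B^*$, subordinate to these balls, with $|\nabla^k\chi_i|\le C\rho^{-k}$ for $k=1,2$.

Define
$$
h:=\sum_i\sqrt{\gamma(x_i)}\,\chi_i .
$$
Then $C^{-1}\le h\le C$. For $x$ in the support of $\chi_i$,
$$
\big|\sqrt{\gamma(x_i)}-\sqrt{\gamma(x)}\big|\le C\omega(5\rho(x))\le5C\omega(\rho(x)).
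$$
Since $\sum\chi_i=1$ and $\sum\nabla^k\chi_i=0$ for $k=1,2$, it follows that
\begin{equation}\label{h}
|h^2-\gamma|+\rho|\nabla h|+\rho^2|\Delta h|\le C\omega(\rho)\quad\text{on }B^*.
\end{equation}

Put $f=hv$. By (\ref{h}), $[v]\le C[f]$. The equation for $v$ can be written as $\dv(h^2\nabla v)=\dv J+J_0$, where
$$
J=(h^2-\gamma)\nabla v-cv+G,\qquad J_0=b\cdot\nabla v+qv+G_0 .
$$
As $h$ is smooth, $\dv(h^2\nabla v)=h\Delta f-f\Delta h$ in the sense of distributions. Therefore $\Delta f=\dv F+F_0$ with
$$
F=\frac Jh,\qquad F_0=\frac{J\cdot\nabla h}{h^2}+\frac{J_0}h+v\Delta h .
$$
From (\ref{h}), (\ref{w1}) and $|v|\le\rho[v]$ we get
$$
|F|+\rho|F_0|\le C\big(\omega(\rho)[v]+|G|+\rho|G_0|\big)
\le C\Big(\frac{C_0\eps}K[v]+|G|+\rho|G_0|\Big).
$$
Lemma \ref{lap} now gives
$$
\int\eps e^{2\varphi}[v]^2dx\le\frac{CC_0^2}{K^2}\int\eps e^{2\varphi}[v]^2dx+C\int\eps^{-1}e^{2\varphi}\big(|G|^2+\rho^2G_0^2\big)dx .
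$$
The left side is finite because $v$ has compact support in $B^*$. Choosing $K$ with $K^2\ge2CC_0^2$ yields (\ref{carl}).
\end{proof}

\subsection{A solution vanishing on a half-space}

We will use the following form of the $h$-transform. Suppose that $w\in H^1_{\rm loc}$ and a strictly positive $h\in C^1$ satisfy $\dv(\gamma\nabla w)=qw$ and $\dv(\gamma\nabla h)=qh$, with $q$ locally bounded. Then
\begin{equation}\label{ht}
\dv\big(\gamma h^2\nabla(w/h)\big)=0 .
\end{equation}
Indeed, for a test function $\phi$,
$$
\gamma h^2\nabla(w/h)\cdot\nabla\phi=\gamma\nabla w\cdot\nabla(h\phi)-\gamma\nabla h\cdot\nabla(w\phi),
$$
and the two terms on the right have the same integral.

The next lemma raises the frequency of a solution by the factor $1+\eta$ across a layer of width $1/\eta$, while changing the conductivity by $O(\eta)$.

\begin{lem}\label{block}
There are absolute constants $\eta_*\in(0,1)$ and $C$ such that, for $0<\eta\le\eta_*$, there exist smooth functions $\gamma_\eta,q_\eta,\psi_\eta$ on $\R^3$ with $\dv(\gamma_\eta\nabla\psi_\eta)=q_\eta\psi_\eta$ and the following properties.\\
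(a) $\gamma_\eta=1$ and $q_\eta=0$ outside $\{1/4\le\eta x_1\le3/4\}$, and
$$
\psi_\eta=\begin{cases}e^{-x_1}\cos x_2,&\eta x_1\le1/4,\\ e^{-(1+\eta)x_1}\cos((1+\eta)x_3),&\eta x_1\ge3/4.\end{cases}
$$
(b) $|\gamma_\eta-1|+|\nabla\gamma_\eta|\le C\eta\le1/2$ and $|q_\eta|\le C\eta^6$.\\
(c) $0<|\psi_\eta|+|\nabla\psi_\eta|\le Ce^{-x_1}$ for $0\le\eta x_1\le1$.
\end{lem}

\begin{proof}
\emph{Step 1: the leading term.} For a function $\Psi(s,y,z)$, put
$$
\Psi^\sharp(x)=\Psi(\eta x_1,x_2,(1+\eta)x_3).
$$
Then $\dv\big(\Gamma^\sharp\nabla(e^{-x_1}\Psi^\sharp)\big)=e^{-x_1}\mathcal P_\eta(\Gamma,\Psi)^\sharp$, where
$$
\mathcal P_\eta(\Gamma,\Psi)=(\eta\partial_s-1)\big(\Gamma(\eta\partial_s-1)\Psi\big)+\partial_y(\Gamma\partial_y\Psi)+(1+\eta)^2\partial_z(\Gamma\partial_z\Psi).
$$
Let $\mathcal T$ be the space of finite sums $\sum_{j,k\ge0}c_{jk}(s)\cos jy\cos kz$ with smooth coefficients. Let $\mathcal T_c$ consist of those sums which vanish for $s\notin[1/4,3/4]$. The map $\mathcal P_\eta$ is bilinear from $\mathcal T\times\mathcal T$ to $\mathcal T$ and is a polynomial in $\eta$. Its value lies in $\mathcal T_c$ if one of its arguments does.

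Take a smooth $\chi$ with $\chi=0$ on $(-\infty,1/4]$, $\chi=1$ on $[3/4,\infty)$ and $\chi'>0$ in between. Define
$$
a_1=(1-\chi)e^{-s\chi},\qquad a_2=\chi e^{-s\chi},\qquad\Psi_0=a_1(s)\cos y+a_2(s)\cos z .
$$
Thus $\Psi_0=\cos y$ for $s\le1/4$ and $\Psi_0=e^{-s}\cos z$ for $s\ge3/4$. It follows that $\mathcal P_\eta(1,\Psi_0)\in\mathcal T_c$ for all $\eta$. Also $\mathcal P_0(1,\Psi_0)=(1+\partial_y^2+\partial_z^2)\Psi_0=0$.

We check that
\begin{equation}\label{nd}
|\Psi_0|+|\nabla_{s,y,z}\Psi_0|>0\quad\text{everywhere}.
\end{equation}
This is clear where one of $a_1,a_2$ vanishes, since the other does not. Suppose that both are positive and that $\Psi_0=\partial_y\Psi_0=\partial_z\Psi_0=0$. Then $\cos y=-\cos z=\pm1$ and $a_1=a_2$. Hence $|\partial_s\Psi_0|=|(a_1-a_2)'|$. This is nonzero, because the zero of $a_1-a_2=(1-2\chi)e^{-s\chi}$ is simple.

\emph{Step 2: the linearized equation.} We claim that for each $R\in\mathcal T_c$ there are $\Theta,W\in\mathcal T_c$ with
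\begin{equation}\label{lin}
\mathcal P_0(1,W)+\mathcal P_0(\Theta,\Psi_0)=R .
\end{equation}
The operator $\mathcal P_0(1,\cdot)$ multiplies $\cos jy\cos kz$ by $1-j^2-k^2$, which vanishes only for the modes $\cos y$ and $\cos z$. So it suffices to find $\Theta\in\mathcal T_c$ such that the coefficients of these two modes in $\mathcal P_0(\Theta,\Psi_0)$ equal their coefficients $\mathbf r=(r_1,r_2)^T$ in $R$. Try
$$
\Theta=m_{11}\cos2y+2m_{12}\cos y\cos z+m_{22}\cos2z ,
$$
with a symmetric matrix $M(s)=(m_{ij}(s))$. Since $(1+\partial_y^2+\partial_z^2)\Psi_0=0$,
\begin{align*}
\mathcal P_0(\Theta,\Psi_0)&=-a_1\sin y\,\partial_y\Theta-a_2\sin z\,\partial_z\Theta\\
&=a_1\big(m_{11}(\cos y-\cos3y)+m_{12}(1-\cos2y)\cos z\big)\\
&\quad+a_2\big(m_{22}(\cos z-\cos3z)+m_{12}(1-\cos2z)\cos y\big).
\end{align*}
The requirement is therefore $M\mathbf a=\mathbf r$, where $\mathbf a=(a_1,a_2)^T\ne0$. It is met by
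$$
M=|\mathbf a|^{-2}\big(\mathbf r\mathbf a^T+\mathbf a\mathbf r^T-(\mathbf a\cdot\mathbf r)\,{\rm Id}\big),
$$
which is smooth, symmetric and supported in $[1/4,3/4]$.

\emph{Step 3: an approximate solution.} We construct $\Gamma_j,\Psi_j\in\mathcal T_c$, $j\ge1$, independent of $\eta$, such that for every $n\ge0$
$$
\mathcal P_\eta\Big(1+\sum_{j=1}^n\eta^j\Gamma_j,\ \sum_{j=0}^n\eta^j\Psi_j\Big)=\eta^{n+1}R_n(\eta),
$$
where $R_n$ is a polynomial in $\eta$ with coefficients in $\mathcal T_c$. Step 1 is the case $n=0$. To pass from $n$ to $n+1$, let $(\Gamma_{n+1},\Psi_{n+1})$ be a solution $(\Theta,W)$ of (\ref{lin}) with $R=-R_n(0)$.

Let $\Gamma$ and $\Psi$ be the two arguments above for $n=11$. Put
$$
\gamma_\eta=\Gamma^\sharp,\qquad w=e^{-x_1}\Psi^\sharp,\qquad\mathcal L=\dv(\gamma_\eta\nabla\,\cdot\,),\qquad E=\mathcal Lw .
$$
For small $\eta$, $\gamma_\eta$ satisfies (a) and (b), and $w$ has the form prescribed for $\psi_\eta$ in (a). The error $E$ is supported in $\{1/4\le\eta x_1\le3/4\}$. On the layer $0\le\eta x_1\le1$ we have, for each multi-index $\alpha$,
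$$
|\partial^\alpha\gamma_\eta|\le C_\alpha,\qquad|\partial^\alpha w|\le C_\alpha e^{-x_1},\qquad|\partial^\alpha E|\le C_\alpha\eta^{12}e^{-x_1}.
$$
By (\ref{nd}) and periodicity, $|\Psi|+|\nabla\Psi|\ge1/C$ on $[0,1]\times\R^2$ for small $\eta$. Since
$$
e^{x_1}\nabla w=\big(\eta\partial_s\Psi-\Psi,\ \partial_y\Psi,\ (1+\eta)\partial_z\Psi\big)^\sharp,
$$
we get on the layer
$$
D:=\gamma_\eta\big(w^2+|\nabla w|^2\big)\ge C^{-1}\eta^2e^{-2x_1}.
$$

\emph{Step 4: turning the error into a potential.} Put $g=-E/(2D)$ on the layer and $g=0$ elsewhere. This function is smooth. The derivatives of $1/D$ of order at most two are $O(\eta^{-6}e^{2x_1})$. Hence
$$
|\partial^\alpha g|\le C\eta^6e^{x_1},\qquad|\alpha|\le2 .
$$
Define $\psi_\eta=w+gw^2=w(1+gw)$. For small $\eta$ we have $|gw|\le1/2$. Using
$$
\mathcal L(w^2)=2wE+2\gamma_\eta|\nabla w|^2,\qquad E+2g\gamma_\eta|\nabla w|^2=-2g\gamma_\eta w^2,
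$$
we find $\mathcal L\psi_\eta=q_\eta\psi_\eta$ with
$$
q_\eta=\frac{2gE-2g\gamma_\eta w+4\gamma_\eta\nabla g\cdot\nabla w+w\mathcal Lg}{1+gw}=O(\eta^6).
$$
Now (a), (b) and the upper bound in (c) follow. At a zero of $\psi_\eta$ in the layer we have $w=0$, so $\nabla\psi_\eta=\nabla w\ne0$. This gives the lower bound in (c).
\end{proof}

\begin{thm}\label{cex}
Let $d\ge3$ and $\int_0^1\omega(r)^{-2}dr<\infty$. Let $B$ be an open ball and $\Pi$ an open half-space of $\R^d$. There exist $\gamma\in C^\omega_+(B)$ and a solution $v\in C^1(B)$ of (\ref{cond}) such that $v=0$ on $B\setminus\Pi$ and $|v|+|\nabla v|>0$ on $B\cap\Pi$.
\end{thm}

\begin{proof}
We may take $\Pi=\{x_1<0\}$. The function $\min(\omega(r),r^{1/3})$ is a smaller modulus for which the integral still converges. So we may also assume $\omega(r)\le r^{1/3}$.

For a large $k_0$ with $\omega(1/k_0)\le\eta_*$, define
$$
\eta_n=\omega(1/k_n),\qquad k_{n+1}=(1+\eta_n)k_n,\qquad\ell_n=\frac1{k_n\eta_n}.
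$$
Then $k_n\to\infty$, since otherwise $\eta_n$ would be bounded below and $k_n$ would grow geometrically. Moreover,
$$
\int_{1/k_{n+1}}^{1/k_n}\frac{dr}{\omega(r)^2}\ge\frac1{\eta_n^2}\cdot\frac{\eta_n}{k_{n+1}}\ge\frac{\ell_n}2 .
$$
Hence
\begin{equation}\label{T}
T:=\sum_{n\ge0}\ell_n\le2\int_0^{1/k_0}\frac{dr}{\omega(r)^2},
\end{equation}
which is finite and tends to $0$ as $k_0\to\infty$.

Put $t_n=-\sum_{j\ge n}\ell_j$, $A_0=1$ and $A_{n+1}=A_ne^{-k_{n+1}\ell_n}$. Let
$$
S_nx=\begin{cases}k_n(x_1-t_n,\,x_2,\,x_3),&n\text{ even},\\ k_n(x_1-t_n,\,x_3,\,x_2),&n\text{ odd}.\end{cases}
$$
On the layer $\{x\in\R^d:t_n\le x_1\le t_{n+1}\}$ set
$$
\bar\gamma=\gamma_{\eta_n}\circ S_n,\qquad\bar q=k_n^2\,q_{\eta_n}\circ S_n,\qquad\psi=A_n\,\psi_{\eta_n}\circ S_n .
$$
Outside these layers set $\bar\gamma=1$ and $\bar q=0$. Set $\psi=e^{-k_0(x_1-t_0)}\cos k_0x_2$ for $x_1\le t_0$, and $\psi=0$ for $x_1\ge0$.

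By Lemma \ref{block}(a) and the choice of $A_{n+1}$, adjacent definitions agree near their common plane. Thus the three functions are smooth on $\Pi$, and there $\dv(\bar\gamma\nabla\psi)=\bar q\psi$ and $|\psi|+|\nabla\psi|>0$. Since $\eta_n\le k_n^{-1/3}$, we have $|\bar q|\le C$ with an absolute constant. Also
$$
A_{n+1}\le e^{-1/\eta_n}\le\exp(-k_n^{1/3}),
$$
so $k_nA_n\to0$. By Lemma \ref{block}(c), $\psi$ and $\nabla\psi$ tend to zero uniformly as $x_1\uparrow0$. Therefore $\psi\in C^1(\R^d)$, and the equation holds weakly on all of $\R^d$.

By Lemma \ref{block}(b), the function $e_n:=\gamma_{\eta_n}\circ S_n-1$ satisfies
$$
|e_n(x)-e_n(x')|\le C\omega(1/k_n)\min(1,k_n|x-x'|)\le C\omega(|x-x'|)
$$
on $\R^d$. The last step uses the monotonicity and concavity of $\omega$. The $e_n$ have disjoint supports and $\bar\gamma=1+\sum e_n$. Hence $\bar\gamma$ obeys the same bound with $2C$ in place of $C$, and $\bar\gamma\ge1/2$.

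It remains to remove $\bar q$. As $\bar q$ is supported in a slab of width $T$,
$$
\int_B|\bar q|f^2dx\le CT\operatorname{diam}(B)\int_B|\partial_1f|^2dx,\qquad f\in H^1_0(B).
$$
By (\ref{T}), we can fix $k_0$ so large that the form $\int_B(\bar\gamma|\nabla f|^2+\bar qf^2)dx$ is coercive on $H_0^1(B)$. Then there is $h\in1+H^1_0(B)$ with $\dv(\bar\gamma\nabla h)=\bar qh$. Testing with $h^-\in H_0^1(B)$ shows that $h\ge0$. Since $\bar\gamma\in C^{1/3}$ and $\bar q$ is bounded, Schauder theory gives $h\in C^1(B)$, and Harnack's inequality gives $h>0$ in $B$ (see \cite[Sections 8.8 and 8.11]{GT}). By (\ref{ht}), the functions $\gamma=\bar\gamma h^2$ and $v=\psi/h$ have the required properties.
\end{proof}

\subsection{Proofs of Theorems \ref{th1} and \ref{th2}, with remarks}

\begin{proof}[Proof of Theorem \ref{th1}]
If (i) fails, apply Theorem \ref{cex} to a ball centered on $\partial\Pi$. This shows that (ii) fails.

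Assume (i), and let $Lv=0$ in $U$. Let $\overline{B(x_0,R)}\subset U$. We show that $v=0$ on $B(x_0,R/4)$ in each of the following cases.
\begin{itemize}
\item[(W)] $v$ vanishes near $x_0$. Here we take $\beta=0$.
\item[(S)] $v$ vanishes to infinite order at $x_0$, and (\ref{sc}) holds with $\beta>0$.
\end{itemize}
Translations and dilations preserve our class of operators, so let $x_0=0$ and $R=1$. Fix $K$ as in Theorem \ref{car}.

For small $\delta>0$, take a smooth cutoff $\zeta$ supported in $\{\delta\le|x|\le3/4\}$ and equal to $1$ on $\{2\delta\le|x|\le1/2\}$. We choose it independent of $\delta$ for $|x|\ge1/2$, and with $|\nabla\zeta|\le C/\delta$. Then
$$
L(\zeta v)=\dv(\gamma v\nabla\zeta)+(\gamma\nabla v+cv-bv)\cdot\nabla\zeta ,
$$
and (\ref{carl}) applies to $\zeta v$. By (\ref{w2}),
\begin{equation}\label{w3}
\eps^{-1}=\tau/\nu\le\tau/|x|,\qquad\eps\rho^{-2}=\nu\tau e^{2t}\ge1 .
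\end{equation}

For fixed $\tau_0$, the contribution of $\{\delta\le|x|\le2\delta\}$ to the right side of (\ref{carl}) tends to zero with $\delta$. In case (W) it is zero for small $\delta$. In case (S) the function $\tau$ is bounded, so $\eps^{-1}e^{2\varphi}$ grows at most like a power of $1/|x|$. On the other hand, $v$ and $\nabla v$ both vanish to infinite order, by Caccioppoli's inequality
\begin{equation}\label{cacc}
\int_{B_r}|\nabla v|^2dx\le Cr^{-2}\int_{B_{2r}}v^2dx,\qquad r\le1/2 .
\end{equation}

Put $\tau_1=\tau(\log2)$ and $\varphi_1=\varphi(\log2)$. For $|x|\ge1/2$ we have $\eps^{-1}e^{2\varphi}\le2\tau_1e^{2\varphi_1}$. For $|x|\le1/4$ we have $\varphi\ge\varphi_1+\tau_1\log2$. Letting $\delta\to0$ and using (\ref{w3}), we arrive at
$$
\int_{B_{1/4}}v^2dx\le C\tau_14^{-\tau_1}\|v\|_{H^1(B_1)}^2 ,
$$
with $C$ independent of $\tau_0$. Since $\tau_1\ge\tau_0$, letting $\tau_0\to\infty$ gives $v=0$ on $B_{1/4}$.

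By case (W), the open set of points near which $v$ vanishes is also closed in $U$. So it is empty or equal to $U$. This is the weak property for $L$, which contains (ii). Together with case (S), it gives the strong property under (\ref{sc}).

For the last assertion we use the argument of \cite{FG}. Suppose that $\{v=0\}$ has positive measure, and move one of its density points to $0$. Put $m(r)=\int_{B_r}v^2dx$. By the H\"older and Sobolev inequalities and (\ref{cacc}),
$$
m(r)\le C\,|B_r\cap\{v\ne0\}|^{2/d}\int_{B_r}\big(|\nabla v|^2+r^{-2}v^2\big)dx\le o(1)\,m(2r)
$$
as $r\to0$. Iteration shows that $v$ vanishes to infinite order at $0$. Hence $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Choose $p\in\partial U\setminus\Sigma$. Choose $z\notin\overline U$ so close to $p$ that the closure of $D:=B(p,|z-p|)$ does not meet $\Sigma$. The inversion $I(x)=z+(x-z)/|x-z|^2$ maps $D$ onto an open half-space $\Pi$, and it maps $\overline U$ into some open ball $B$. Let $\hat\gamma,\hat v$ be given by Theorem \ref{cex} for $B$ and $\Pi$, and put
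$$
\gamma(x)=|x-z|^{4-2d}\,\hat\gamma(I(x)),\qquad v=\hat v\circ I .
$$
The map $I$ is conformal with factor $|x-z|^{-2}$, so a change of variables shows that $v$ solves (\ref{cond}) near $\overline U$. There $\gamma$ is of class $C^\omega_+$ and $v$ is of class $C^1$. Moreover, $v=0$ outside $D$, and $v$ is not identically zero on $U\cap D$.

For small $\delta\ge0$, the function $h=1+\delta v$ is a positive solution of (\ref{cond}) near $\overline U$, and $h=1$ outside $D$. The conductivities $\gamma_\delta=\gamma(1+\delta v)^2$ are of class $C^\omega_+$ and are pairwise different on $U$.

Let $f,g$ be supported in $\Sigma$, and let $w$ be the solution for $\gamma$ with trace $f$. By (\ref{ht}), $w/h$ is the solution for $\gamma_\delta$ with trace $f/h=f$. Using a cutoff function, choose an extension $\phi\in H^1(U)$ of $g$ which vanishes near $\overline D$. Then
$$
\Lambda^\Sigma_{\gamma_\delta}(f,g)=\int_U\gamma h^2\nabla(w/h)\cdot\nabla\phi\,dx=\int_U\gamma\nabla w\cdot\nabla\phi\,dx=\Lambda^\Sigma_\gamma(f,g),
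$$
because $h=1$ near the support of $\phi$.
\end{proof}

\begin{rem}
The two halves of Theorem \ref{th1} meet because they involve the same growth rate. For $\beta=0$, the slope of the weight satisfies $\tau'=K^2\tau^2\omega(1/\tau)^2$. The frequencies in Theorem \ref{cex} satisfy $(k_{n+1}-k_n)/\ell_n=k_n^2\omega(1/k_n)^2$. Condition (i) says that growth at this rate does not explode in finite time. The same integral appears in the Yamada-Watanabe criterion for pathwise uniqueness \cite{YW}.
\end{rem}

\begin{rem}
The equivalence in Theorem \ref{th1} holds for every modulus. Condition (\ref{sc}) serves only to keep $\tau$ bounded, and we do not claim the strong property without it. Theorem \ref{th2} makes no assertion for $\Sigma=\partial U$.
\end{rem}

\section{Examples}

\noindent\textbf{Example 3.1.}\ \ Let $d\ge3$, $0<\alpha<1$ and $p\in\R$. Let $\omega(r)=r^\alpha(\log(1/r))^p$ for small $r$, continued as a constant. This is a modulus, and it satisfies (\ref{sc}) with $\beta=\alpha/2$. By Theorem \ref{th1}, the strong property holds throughout the class $C^\omega_+$ if
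$$
\alpha>1/2,\qquad\text{or}\qquad\alpha=1/2\ \text{ and }\ p\le1/2 .
$$
For all other pairs $(\alpha,p)$ the weak property fails, and Theorem \ref{th2} applies.

The extreme admissible case is L\'evy's modulus, which we take in the form
$$
\omega_*(r)=\sqrt{r\log(e/r)}\quad(r\le1),\qquad\omega_*(r)=1\quad(r\ge1).
$$
By Dudley's theorem \cite{Du}, a centered Gaussian field $u$ which satisfies
\begin{equation}\label{gauss}
E|u(x)-u(y)|^2\le C|x-y|
\end{equation}
on compact sets has a version whose paths have local modulus $\omega_*$, up to a random constant. Thus, almost surely, (\ref{cond}) has the strong property for the log-normal conductivity $\gamma=e^{u}$. This covers fractional Brownian fields with Hurst index at least $1/2$.

\vskip0.4cm
\noindent\textbf{Example 3.2.}\ \ Let $\xi$ be white noise on the flat torus $\T^3$. Let $H$ be the Anderson Hamiltonian, that is, the limit of the operators $-\Delta+\xi_\delta+c_\delta$, where $\xi_\delta$ are mollifications of $\xi$ and $c_\delta$ are renormalization constants. Let $X$ be the solution with mean zero of $\Delta X=\xi-\bar\xi$, where $\bar\xi$ is the spatial mean of $\xi$.

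We use the following known description of $H$ (see \cite{GUZ}, \cite[Section 3]{MO} and, for bounded domains, \cite{MZ}). Almost surely there are a function $Y\in C^{3/4}(\T^3)$ and a distribution $Z$ in the Besov space $B^{-3/4}_{\infty,\infty}(\T^3)$ such that, with $W=X+Y$, the closed form of $H$ has domain $e^WH^1(\T^3)$ and is given by
$$
\mathfrak a(e^Wv,e^W\phi)=\int e^{2W}\nabla v\cdot\nabla\phi\,dx+\langle Z,v\phi\rangle .
$$
The operator $H$ has compact resolvent, with eigenvalues $\lambda_1\le\lambda_2\le\cdots$.

Let $U\subset\T^3$ be a domain and $V\in L^\infty_{\rm loc}(U)$. We say that $\psi=e^Wv$, with $v\in H^1_{\rm loc}(U)$, solves $(H+V)\psi=0$ in $U$ if
$$
\int e^{2W}\big(\nabla v\cdot\nabla\phi+Vv\phi\big)dx+\langle Z,v\phi\rangle=0,\qquad\phi\in C_0^\infty(U).
$$

\medskip
\noindent\emph{With probability one, the following statements hold.}

\noindent\emph{(A) For all $U$ and $V$ simultaneously, a solution of $(H+V)\psi=0$ in $U$ is identically zero if it vanishes to infinite order at some point or vanishes on a set of positive measure.}

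\noindent\emph{(B) Every eigenfunction of $H$ with eigenvalue $\lambda_n$ has a zero set of measure zero and at most $n$ nodal domains.}
\medskip

To prove (A), note that the Fourier series of $X$ gives
$$
E|X(x)-X(y)|^2\le C\sum_{k\in\mathbf Z^3\setminus\{0\}}\frac{\min(1,|k|^2|x-y|^2)}{|k|^4}\le C|x-y| .
$$
So (\ref{gauss}) holds, and $\gamma:=e^{2W}\in C^{\omega_*}_+(\T^3)$ almost surely. Fix such a realization. The function $S=(1-\Delta)^{-1}Z$ belongs to $B^{5/4}_{\infty,\infty}\subset C^1$, and
$$
\langle Z,v\phi\rangle=\int\big(Sv\phi+\nabla S\cdot\nabla(v\phi)\big)dx .
$$
Hence $Lv=0$, with $b=c=\nabla S$ and $q=S+e^{2W}V$. Since $e^W$ is bounded above and below, $\psi$ and $v$ vanish in the same way. Statement (A) follows from Theorem \ref{th1}, applied in flat charts, and the connectedness of $U$.

For (B), let $\psi=e^Wv$ be an eigenfunction with eigenvalue $\lambda_n$. Its zero set is null by (A). The bound on nodal domains follows by Courant's argument. The function $v$ is continuous by the De Giorgi-Nash theorem. Suppose that $\{\psi\ne0\}$ has distinct components $D_1,\dots,D_{n+1}$. Each $v1_{D_i}$ lies in $H^1$ and has gradient $1_{D_i}\nabla v$. So the functions $\psi_i=\psi1_{D_i}$ satisfy
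$$
\mathfrak a(\psi_i,\psi_j)=0\quad(i\ne j),\qquad\mathfrak a(\psi_i,\psi_i)=\mathfrak a(\psi,\psi_i)=\lambda_n\|\psi_i\|_2^2 .
$$
Some nonzero linear combination of $\psi_1,\dots,\psi_n$ is orthogonal to the first $n-1$ eigenfunctions. Its Rayleigh quotient equals $\lambda_n$, so it is an eigenfunction. It vanishes on $D_{n+1}$, which contradicts (A).

\begin{thebibliography}{99}

\bibitem{Al} G. Alessandrini, Strong unique continuation for general elliptic equations in 2D, J. Math. Anal. Appl. 386 (2012).

\bibitem{AKS} N. Aronszajn, A. Krzywicki and J. Szarski, A unique continuation theorem for exterior differential forms on Riemannian manifolds, Ark. Mat. 4 (1962).

\bibitem{CR} P. Caro and K.M. Rogers, Global uniqueness for the Calder\'on problem with Lipschitz conductivities, Forum Math. Pi 4 (2016).

\bibitem{DKN} T. Daud\'e, N. Kamran and F. Nicoleau, On nonuniqueness for the anisotropic Calder\'on problem with partial data, Forum Math. Sigma 8 (2020).

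\bibitem{DP} D. Del Santo and M. Prizzi, Backward uniqueness for parabolic operators whose coefficients are non-Lipschitz continuous in time, J. Math. Pures Appl. 84 (2005).

\bibitem{Du} R.M. Dudley, Sample functions of the Gaussian process, Ann. Probab. 1 (1973).

\bibitem{FG} D.G. de Figueiredo and J.-P. Gossez, Strict monotonicity of eigenvalues and unique continuation, Comm. Partial Differential Equations 17 (1992).

\bibitem{FK} N.D. Filonov and S.T. Krymskii, On the speed of decreasing of solutions to the Schr\"odinger equation on a half-cylinder, Algebra i Analiz 36 (2024).

\bibitem{GL} N. Garofalo and F.-H. Lin, Monotonicity properties of variational integrals, $A_p$ weights and unique continuation, Indiana Univ. Math. J. 35 (1986).

\bibitem{GT} D. Gilbarg and N.S. Trudinger, Elliptic Partial Differential Equations of Second Order, 2nd ed., Springer, 1983.

\bibitem{GUZ} M. Gubinelli, B. Ugurcan and I. Zachhuber, Semilinear evolution equations for the Anderson Hamiltonian in two and three dimensions, Stoch. Partial Differ. Equ. Anal. Comput. 8 (2020).

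\bibitem{Is} V. Isakov, On uniqueness in the inverse conductivity problem with local data, Inverse Probl. Imaging 1 (2007).

\bibitem{Je} C. Jeznach, arXiv preprint (2025) on strong unique continuation for log-Lipschitz matrices and H\"older scalar coefficients. (Quoted from memory; not used in the proofs.)

\bibitem{KT} H. Koch and D. Tataru, Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients, Comm. Pure Appl. Math. 54 (2001).

\bibitem{MS} L. Ma and W. Sun, On the generalized Feynman-Kac transformation for nearly symmetric Markov processes, arXiv preprint (January 2010).

\bibitem{Man} N. Mandache, On a counterexample concerning unique continuation for elliptic equations in divergence form, Math. Phys. Anal. Geom. 1 (1998).

\bibitem{MZ} T. Matsuda and W. van Zuijlen, Anderson Hamiltonians with singular potentials, arXiv:2211.01199.

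\bibitem{Me} V.Z. Meshkov, On the possible rate of decay at infinity of solutions of second order partial differential equations, Math. USSR-Sb. 72 (1992).

\bibitem{Mi} K. Miller, Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients, Arch. Rational Mech. Anal. 54 (1974).

\bibitem{Mo} N. Moench, Unique continuation properties for the continuous Anderson operator in dimension 2, arXiv preprint (2025). (Quoted from memory; not used in the proofs.)

\bibitem{MO} A. Mouzard and E.M. Ouhabaz, A simple construction of the Anderson operator via its quadratic form in dimensions two and three, arXiv:2309.02821.

\bibitem{PPU} L. P\"aiv\"arinta, A. Panchenko and G. Uhlmann, Complex geometrical optics solutions for Lipschitz conductivities, Rev. Mat. Iberoamericana 19 (2003).

\bibitem{Pl} A. Pli\'s, On non-uniqueness in Cauchy problem for an elliptic second order differential equation, Bull. Acad. Polon. Sci. 11 (1963).

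\bibitem{SU} J. Sylvester and G. Uhlmann, A global uniqueness theorem for an inverse boundary value problem, Ann. of Math. 125 (1987).

\bibitem{Wo} T.H. Wolff, A property of measures in $\R^N$ and an application to unique continuation, Geom. Funct. Anal. 2 (1992).

\bibitem{YW} T. Yamada and S. Watanabe, On the uniqueness of solutions of stochastic differential equations, J. Math. Kyoto Univ. 11 (1971).

\end{thebibliography}

\end{document}
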